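\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\im}{\mathsf{i}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\hsa}{\mathcal{A}^{\mathrm{hs};\varpi}}
\newcommand{\hsai}{\mathcal{A}^{\mathrm{hs};\infty}}
\newcommand{\hsl}{\mathcal{L}^{\mathrm{hs};\varpi}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

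\title{Strong characterization of the pinned and critical half-space Airy line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The half-space Airy line ensembles, including the pinned ensemble of Dimitrov, Serio and Yang, satisfy a one-sided Brownian Gibbs property with a boundary parameter $\varpi\in(-\infty,\infty]$. We prove that this property characterizes them. A line ensemble that satisfies it is a randomly rescaled and shifted parabolic half-space Airy line ensemble if and only if its top curve decays faster than linearly. No parabolic shape is assumed.

As a consequence, convergence to these ensembles can be proved without a Pfaffian structure. We use this to show that the half-space KPZ line ensemble converges to the pinned half-space Airy line ensemble throughout the supercritical regime.
\end{abstract}

\maketitle
\tableofcontents

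\section{Introduction and main results}\label{S1}

Half-space models in the Kardar-Parisi-Zhang (KPZ) class undergo a phase transition as the interaction with the boundary varies. It was found for one-point distributions by Baik and Rains \cite{BR}, and the multi-point limits were computed for last passage percolation (LPP) in \cite{BBCS}. The limiting line ensembles are more recent. Dimitrov and Yang \cite{DY} constructed the critical ensembles $\hsa$, $\varpi\in\R$. Dimitrov, Serio and Yang \cite[Theorem 1.13]{DSY} proved that these converge as $\varpi\to\infty$ to the \emph{pinned} ensemble $\hsai$. They predicted that $\hsai$ is the universal supercritical limit, and in particular the limit of the half-space KPZ line ensemble. Since then, Das, Dimitrov and Yang \cite{DDY} have obtained $\hsai$ from geometric LPP, Huang and Yang \cite{HY} have proved concentration of its curves, and Dauvergne and Zhang \cite{DZ} have constructed the half-space directed landscape.

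The convergence theorems in \cite{DY,DSY,DDY} all concern Pfaffian models. In full space one can go beyond exact formulas thanks to Aggarwal and Huang \cite{AH}, who showed that a Brownian Gibbsian line ensemble on $\R$ with an approximately parabolic top curve is the parabolic Airy line ensemble up to an affine shift. (An earlier theorem of Dimitrov and Matetski \cite{DM} requires the full law of the top curve.) Das and Serio \cite{DS} proved that the half-space KPZ line ensemble is tight and that its limit points are Gibbsian and approximately parabolic, but left their uniqueness open. They mention in \cite[Remark 1.6]{DS} a project of Aggarwal, Das and Huang aimed at a half-space version of \cite{AH}, which to our knowledge has not appeared.

\textbf{This paper proves a strong characterization of the half-space Airy line ensembles for all $\varpi\in(-\infty,\infty]$.} Our hypothesis on the top curve is weaker than the parabolic one, and it is both necessary and sufficient.

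\subsection{The half-space Airy line ensembles and their Gibbs property}\label{S1.1}

A line ensemble is a random element $\cL=\{\cL_i\}_{i\ge1}$ of $C(\mathbb N\times[0,\infty))$, with the topology of locally uniform convergence.

Fix an even $n$, a time $b>0$, a floor $f\in C([0,b])$ or $f\equiv-\infty$, and $y_1>\dots>y_n>f(b)$. For $\varpi\in\R$ put $\mu_i=(-1)^i\sqrt2\,\varpi$. Let $\mathsf P_\varpi^{b,y,f}$ be the law of
\[
X_i(t)=y_i+W_i(b-t)+\mu_i(b-t),\qquad 1\le i\le n,\quad t\in[0,b],
\]
conditioned on $X_1>\dots>X_n>f$, where the $W_i$ are independent standard Brownian motions. Let $\mathsf P_\infty^{b,y,f}$ be the pinned law of \cite[Definition 4.7]{DSY}. In it the processes $2^{-1/2}(X_{2i-1}+X_{2i})$ are Brownian motions run backwards from time $b$, the processes $2^{-1/2}(X_{2i-1}-X_{2i})$ are three-dimensional Bessel bridges started from $0$, all are independent, and one then conditions on non-intersection on $(0,b)$.

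\begin{definition}\label{D.Gibbs}
Fix $\varpi\in(-\infty,\infty]$. A line ensemble $\cL$ is \emph{$\varpi$-Gibbsian} if it is non-intersecting on $(0,\infty)$ and the following holds for every even $n$ and $b>0$. Given $\cL$ outside $\{1,\dots,n\}\times[0,b)$, the first $n$ curves on $[0,b]$ have law $\mathsf P^{b,y,f}_\varpi$ with $y_i=\cL_i(b)$ and $f=\cL_{n+1}$.
\end{definition}

Set $\hsl_i(t)=2^{-1/2}(\hsa_i(t)-t^2)$. The characterization uses only the following facts about these ensembles.

\begin{proposition}\label{P.Input}
Fix $\varpi\in(-\infty,\infty]$.
\begin{enumerate}
\item[(a)] The ensemble $\hsl$ is $\varpi$-Gibbsian.
\item[(b)] Almost surely, $\hsa_j(0)+(3\pi j/2)^{2/3}\to0$ as $j\to\infty$.
\item[(c)] The variables $\hsa_1(t)$ are tight as $t\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) is from \cite{DY} for $\varpi\in\R$ and is \cite[Theorem 1.20]{DSY} for $\varpi=\infty$. By \cite[Theorem 1.1]{HY}, there are absolute constants $C,c>0$ such that
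\[
\PP\Big(\big|\hsa_j(t)+(3\pi j/2)^{2/3}\big|\ge uj^{-1/3}\sqrt{\log(2+j)}\Big)\le Ce^{-cu}\qquad\text{for } j\ge2,\ t\ge0,\ u\ge1.
\]
This gives (b), and also tightness from below in (c). For $\varpi=\infty$, part (c) follows from the convergence to the Airy line ensemble in \cite[Theorem 1.23]{DSY}. For $\varpi\in\R$ and $t\ge|\varpi|+2$, the contours in \cite[Definition 1.7]{DSY} can be moved without crossing poles to write the intensity of $\{\hsa_i(t)\}_{i\ge1}$ at $x$ as
\[
\frac1{(2\pi\im)^2}\iint\frac{(z-w+2t)(\varpi+t+z)}{2(z+t)(z+w)(\varpi+t-w)}\,e^{z^3/3+w^3/3-x(z+w)}\,dz\,dw,
\]
where both contours consist of the rays leaving $1$ at angles $\pm\pi/3$. As in \cite[Lemma 3.1]{DSY}, this is at most $Ce^{-2x}$ for $x\ge0$, uniformly in $t$.
\end{proof}

\subsection{Main results}\label{S1.2}

For $\sigma>0$ and $\fc\in\R$ define
\[
\cL_i^{\varpi;\sigma,\fc}(t)=\sigma^{-1}\cL_i^{\mathrm{hs};\varpi/\sigma}(\sigma^2t)+\fc,
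\]
with $\infty/\sigma=\infty$. By Brownian scaling, this ensemble is $\varpi$-Gibbsian.

\begin{theorem}\label{T.Main}
Fix $\varpi\in(-\infty,\infty]$ and let $\cL$ be $\varpi$-Gibbsian. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a deterministic sequence $t_k\to\infty$ such that $\cL_1(t_k)/t_k\to-\infty$ in probability.
\item[(b)] There are random variables $\sigma>0$ and $\fc\in\R$ such that, given $(\sigma,\fc)$, the ensemble $\cL$ has the law of $\cL^{\varpi;\sigma,\fc}$.
\end{enumerate}
In this case $\cL_1(t)/t^2\to-2^{-1/2}\sigma^3$ in probability as $t\to\infty$, and almost surely
\begin{equation}\label{E.Param}
\cL_j(0)=\fc-2^{-1/2}\sigma^{-1}(3\pi j/2)^{2/3}+o(1)\qquad\text{as } j\to\infty.
\end{equation}
\end{theorem}

\begin{remark}
The parabolic shape is thus a consequence of the Gibbs property and superlinear decay. For example, no $\varpi$-Gibbsian ensemble has a top curve asymptotic to $-t^\kappa$ with $\kappa>1$ and $\kappa\ne2$. In contrast to \cite{AH}, no linear tilt can occur. We do not classify the Gibbsian ensembles for which (a) fails.
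\end{remark}

\begin{corollary}\label{C.Main}
Fix $\varpi\in(-\infty,\infty]$.
\begin{enumerate}
\item[(a)] If $\cL$ is $\varpi$-Gibbsian and $\cL_1(t)/t^2\to-2^{-1/2}$ in probability, then $\cL\overset{d}{=}\hsl+\fc$, where $\fc$ is a random variable independent of $\hsl$.
\item[(b)] Let $\cL^n$ be a tight sequence of line ensembles whose limit points satisfy the hypotheses of (a). If $\cL^n_1(t_0)\Rightarrow\hsl_1(t_0)$ for a single $t_0\ge0$, then $\cL^n\Rightarrow\hsl$.
\item[(c)] The law of $\hsl$ is an extreme point of the set of $\varpi$-Gibbsian laws.
\end{enumerate}
\end{corollary}

\begin{remark}
For $\varpi=\infty$, part (b) extends \cite[Theorem 1.13]{DSY} from one Pfaffian family to arbitrary tight sequences with Gibbsian, parabolic limits. The convergence of all correlation functions is replaced by that of one real random variable. We use the construction of $\hsai$ in \cite{DSY} as an input.
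\end{remark}

We next turn to the half-space KPZ line ensemble $\{\mathcal H^\alpha_i(x,T):i\ge1,\,x\le0\}$ of \cite{DS}. Its top curve is the narrow wedge solution at time $T$ of the half-space KPZ equation with boundary parameter $\alpha$. Put
\[
\mathfrak H^{T,\alpha}_i(t)=T^{-1/3}\big(\mathcal H^\alpha_i(-tT^{2/3},T)+T/24\big),\qquad t\ge0.
\]

\begin{theorem}\label{T.KPZ}
Suppose either that $\alpha>0$ is fixed and $\varpi=\infty$, or that $\alpha=\mu T^{-1/3}$ with $\mu\ge0$ fixed and $\varpi=2^{-1/3}\mu$. Then, as $T\to\infty$,
\[
\mathfrak H^{T,\alpha}\Rightarrow\big\{2^{-1/3}\hsa_i(2^{-1/3}t)-t^2/2:\ i\ge1,\ t\ge0\big\}.
\]
\end{theorem}

\begin{remark}\label{R.KPZ}
For $\mu<0$ the proof identifies every limit point up to an independent additive constant. We do not show that this constant vanishes, because the one-point limit that we quote from \cite{IMS} is stated for $\mu\ge0$.
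\end{remark}

\subsection{Ideas behind the proofs and paper outline}\label{S1.3}

The difficulty is to show that the floor $\cL_{n+1}$ leaves no trace as $n\to\infty$, apart from a drift common to all curves. In \cite{AH} the influence of the floor is controlled through a detailed analysis of limit shapes. We use the linearity of the heat equation instead.

Given the floor, the first $n$ curves are approximated by a Doob transform of Brownian motion by a determinant of solutions to the backward heat equation. Dividing this determinant by the Vandermonde determinant leaves a log-concave function, because the floor is a convex constraint on a Hermitian matrix. Log-concavity places the solutions in Tychonoff's uniqueness class, so that they converge to entire functions. In Section \ref{S2} we prove a deterministic Liouville theorem, which says that these limits are canonical products with real zeros, up to a factor $e^{\gamma z}$.

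In Section \ref{S3} we deduce that the ensemble is an infinite log-gas at the origin and that its gaps follow Dyson's equations. In Section \ref{S4} we show that the log-gas is determined by two parameters. In Section \ref{S5} we show that the law at the origin determines the law of the ensemble. Section \ref{S6} contains the proofs of the main results.

Several ingredients have precedents. Recovering an ensemble from its gaps is a step in \cite{AH}. Log-concavity was applied to line ensembles in \cite{Wu,HY}. Infinite Dyson Brownian motions were studied in \cite{KT,Ts,AL}, with entire functions playing a central role in \cite{KT,AL}. Characteristics of the Stieltjes transform, and uniqueness from rigidity and comparison, appear in \cite{HZ}. The moment method in Section \ref{S4} adapts that of \cite{BMP}; see \cite{BH,As} for related characterizations of log-gases.

\section{A Liouville theorem for the heat equation}\label{S2}

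The main result of this section is Proposition \ref{P.Liouville}. A \emph{solution} will mean a smooth solution of $\partial_t\psi+\frac12\partial_z^2\psi=0$. We write $p_t(x,z)=(2\pi t)^{-1/2}e^{-(z-x)^2/2t}$, and $\mathsf N$ for a standard normal variable. We also set $E(w)=(1-w)e^w$, which satisfies $|E(w)|\le e^{|w|^2/2}$ on $\mathbb C$.

\subsection{Zeros under the backward heat flow}\label{S2.1}

Let $\mathcal E$ be the class of entire functions $F$ such that $|F(z)|\le C_\varepsilon e^{\varepsilon|z|^2}$ for every $\varepsilon>0$. We use two classical facts, see \cite[Chapter I]{Le}. An entire quotient of two elements of $\mathcal E$ lies in $\mathcal E$. A nonzero element of $\mathcal E$ cannot be $O(e^{-\delta|z|^2})$ along a ray for any $\delta>0$.

For $F\in\mathcal E$ put $F_t(z)=\EE F(z+\im\sqrt t\,\mathsf N)$. This is a solution, and $F_t\in\mathcal E$ locally uniformly in $t\ge0$. By the mean value property, $F_s(z)=\EE F_t(z+\sqrt{t-s}\,\mathsf N)$ for $s\le t$, and $F_t$ is the only element of $\mathcal E$ that satisfies this identity with $s=0$.

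Suppose a solution $\psi$ vanishes along a smooth curve $\xi$, and $\partial_tq=\frac12\partial_z^2q$. Integration by parts gives
\begin{equation}\label{E.Flux}
\frac d{dt}\int_{\xi(t)}^\infty q\,\psi\,dz=\frac12\,q(t,\xi(t))\,\partial_z\psi(t,\xi(t)).
\end{equation}
Whenever we use this, $q$ has Gaussian decay, while $\psi$ and its derivatives are $O(e^{\varepsilon z^2})$ above $\xi$ for every $\varepsilon>0$, locally uniformly in $t\ge0$.

\begin{lemma}\label{L.Barrier}
Let $\psi$ and $\xi$ be as above for $0<t<T$, with $\psi(t,z)>0$ for $z>\xi(t)$. Let $a>\limsup_{t\downarrow0}\xi(t)$, and suppose $\psi$ is smooth and positive near $(0,a)$. Then $\xi(t)<a+\kappa t$ for $0<t<T$, where $\kappa=\partial_z\log\psi(0,a)$.
\end{lemma}
\begin{proof}
Take $q=(\partial_a-\kappa)p_t(a,z)=((z-a)/t-\kappa)p_t(a,z)$, and let $J(t)$ be the integral in \eqref{E.Flux}. Then $J(0+)=\partial_z\psi(0,a)-\kappa\psi(0,a)=0$. Suppose $t_0$ is the first time at which $\xi(t_0)=a+\kappa t_0$. Before $t_0$ we have $q<0\le\partial_z\psi$ along $\xi$, so $J(t_0)\le0$. This is impossible, since the integrand of $J(t_0)$ is positive.
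\end{proof}

\begin{definition}
A real function $F\in\mathcal E$ is \emph{admissible} if the following hold. For each $t>0$ the real zeros of $F_t$ are simple and form an infinite sequence $\xi_1(t)>\xi_2(t)>\cdots$, and $F_t>0$ on $(\xi_1(t),\infty)$. Each $\xi_j$ is smooth on $(0,\infty)$, and $\limsup_{t\downarrow0}\xi_1(t)<\infty$.
\end{definition}

\begin{lemma}\label{L.Division}
If $F$ is admissible, then so are $e^{\kappa z}F(z)$ for $\kappa\in\R$, and $F(z)/(z-x)$ for any real zero $x$ of $F$.
\end{lemma}
\begin{proof}
The first claim follows from $(e^{\kappa z}F)_t(z)=e^{\kappa z-\kappa^2t/2}F_t(z-\kappa t)$. Let $G=F/(z-x)$. Gaussian integration by parts gives $F_t=(z-x)G_t-tG_t'$, and hence
\[
I(t,z):=t\,p_t(x,z)G_t(z)=\int_z^\infty p_t(x,y)F_t(y)\,dy.
\]
Since $F(x)=0$, we have $\sup_z|I(t,z)|\to0$ as $t\downarrow0$. By \eqref{E.Flux}, the derivative of $t\mapsto I(t,\xi_j(t))$ has the sign of $F_t'(\xi_j(t))$, which is $(-1)^{j-1}$. So $I(t,\xi_j(t))$ has sign $(-1)^{j-1}$ as well. Moreover, $\partial_zI\neq0$ between consecutive zeros of $F_t$. Therefore $G_t$ is positive on $[\xi_1(t),\infty)$ and has exactly one zero in each interval $(\xi_{j+1}(t),\xi_j(t))$. These zeros are simple, and they are smooth in $t$ by the implicit function theorem.
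\end{proof}

\begin{lemma}\label{L.Affine}
Let $F$ be admissible, with real zeros $0>x_1\ge x_2\ge\cdots$ listed with multiplicity, and $\sum_jx_j^{-2}<\infty$. Suppose that $G=F/\prod_jE(z/x_j)$ equals $e^{U}$ on $\R$ with $U$ concave. Then $U$ is affine.
\end{lemma}
\begin{proof}
The product lies in $\mathcal E$, and hence so does $G$. The functions $G^{k}=G\prod_{j>k}E(z/x_j)$ are admissible by Lemma \ref{L.Division}. They converge to $G$, and $G^k_t\to G_t$ by dominated convergence.

Fix $a\in\R$ and take $k$ with $x_{k+1}<a$. As $t\downarrow0$, any finite limit point of the largest zero of $G^k_t$ is a zero of $G^k$, and so it is smaller than $a$. By Lemma \ref{L.Barrier}, $G_t^k(z)>0$ for $z\ge a+t(\log G^k)'(a)$. Letting $k\to\infty$, we obtain
\begin{equation}\label{E.Pos}
G_t(z)\ge0\qquad\text{for } z>\inf_{a\in\R}\big(a+tU'(a)\big).
\end{equation}
If the infimum were finite for some $t>0$, then $U(a)\le-a^2/2t+O(|a|)$ as $a\to-\infty$. Since $U$ lies below an affine function, $G(z)G(-z)\in\mathcal E$ would have Gaussian decay on $\R$, which is impossible. So $G_t\ge0$ on $\R$. It follows that
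\[
e^{U(z)+z^2/2t}=\int_\R e^{zy/t}\,p_t(0,y)\,G_t(y)\,dy
\]
is log-convex. Thus $U''\ge-1/t$ for all $t>0$, and $U''=0$.
\end{proof}

\subsection{Limits of solutions above a floor}\label{S2.2}

For $n$ in an infinite subset of $\mathbb N$, let $f_n\in C([0,T_n])$ and let $g_n$ be bounded and measurable with compact support. With $B$ a Brownian motion, consider the solutions
\begin{equation}\label{E.Psi}
\psi_n(t,z)=\EE\big[g_n(B(T_n))\,\mathbf 1\{B>f_n\text{ on }[t,T_n]\}\ \big|\ B(t)=z\big],\qquad 0\le t<T_n,\quad z>f_n(t).
\end{equation}
We assume that they factor as
\begin{equation}\label{E.Factor}
\psi_n(t,z)=e^{U_n(t,z)}\prod_{j=1}^{n-1}\big(z-\xi^n_j(t)\big),
\end{equation}
where $U_n(t,\cdot)$ is concave and $\xi^n_1>\dots>\xi^n_{n-1}$ are smooth curves lying above $f_n$.

\begin{proposition}\label{P.Liouville}
Suppose that $T_n\to\infty$ and $\xi_j^n(0)\to x_j\in\R$ for each $j$. Suppose that for some $a>x_1$ we have $\psi_n(0,a)=1$ and $\sup_n\partial_z\psi_n(0,a)<\infty$, and that for each $\varepsilon>0$ there is $c_\varepsilon>0$ with
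\begin{equation}\label{E.Lower}
\liminf_{n\to\infty}\psi_n(0,z)\ge c_\varepsilon e^{-\varepsilon z^2}\qquad\text{for } z\ge a.
\end{equation}
Then $f_n(0)\to-\infty$ and $\sum_j(a-x_j)^{-2}<\infty$. Moreover, every subsequence has a further subsequence along which, for some $\gamma\in\R$,
\[
\psi_n(0,z)\to e^{\gamma(z-a)}\prod_{j\ge1}E\Big(\frac{z-a}{x_j-a}\Big)\qquad\text{in } C^\infty_{\mathrm{loc}}(\R).
\]
\end{proposition}
\begin{proof}
We pass to subsequences freely and argue in four steps. The hypotheses are preserved by translations and by the maps $\psi\mapsto e^{-\kappa z-\kappa^2t/2}\psi(t,z+\kappa t)$. We may thus assume $a=0$ and $\partial_z\psi_n(0,0)\le0$. Then $\psi_n(0,z)\le1$ for $z\ge0$ by log-concavity, and $\xi_1^n(t)<0$ for all $t$ by Lemma \ref{L.Barrier}.

\step{1} We first obtain a positive limit for $z>2$. Let $p^0_r(z,y)=p_r(z,y)-p_r(z,-y)$ and $\ell_r(z)=(z/r)p_r(z,0)$. Stopping the Brownian motion at $0$ gives, for $0\le t<R<T_n$ and $z>0$,
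\begin{equation}\label{E.Rep}
\psi_n(t,z)=\int_0^\infty p^0_{R-t}(z,y)\psi_n(R,y)\,dy+\int_t^R\ell_{r-t}(z)\psi_n(r,0)\,dr.
\end{equation}
Both integrands are positive. For $t\le R/2$ and $z\in[2,L]$ we have $p^0_{R-t}(z,y)\le Cp^0_R(2z,y)$ and $\ell_{r-t}(z)\le C\ell_r(1)$, with $C=C(R,L)$. Hence $\psi_n(t,z)\le C(\psi_n(0,2z)+\psi_n(0,1))\le2C$. Interior estimates for the backward heat equation involve only later times. So $\psi_n$ converges in $C^\infty_{\mathrm{loc}}([0,\infty)\times(2,\infty))$ to a solution $\psi\ge0$.

We claim that $\psi>0$. Otherwise the strong maximum principle gives $\psi(R,\cdot)\equiv0$ for some $R>0$. Consider \eqref{E.Rep} with $t=0$ and $z\ge3$. Comparing kernels shows that the second integral and the part $y\le3$ of the first are at most $C_Re^{-z^2/3R}\psi_n(0,1)$. The part $3\le y\le L$ tends to $0$ as $n\to\infty$. The part $y\ge L$ is at most
\[
\psi_n(0,z+1)\sup_{y\ge L}\frac{p^0_R(z,y)}{p^0_R(z+1,y)},
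\]
which tends to $0$ as $L\to\infty$, uniformly in $n$. Thus $\psi(0,z)\le C_Re^{-z^2/3R}$, contradicting \eqref{E.Lower}.

By \eqref{E.Rep}, $\psi(t,z)\ge\int_3^4p^0_{R-t}(z,y)\psi(R,y)\,dy$ for every $R>t$. Therefore $\liminf_{z\to\infty}z^{-2}\log\psi(t,z)\ge0$. Since $\log\psi(t,\cdot)$ is concave, we conclude that
\begin{equation}\label{E.Flat}
\inf_{y>2}\big(-\partial_y^2\log\psi(t,y)\big)=0\qquad\text{for each } t\ge0.
\end{equation}

\step{2} We now show that the limit is entire. For $y>2$ let $v_n=\partial_y\log\psi_n(t,y)$ and $S_n=-\partial^2_y\log\psi_n(t,y)$. By \eqref{E.Factor} and the concavity of $U_n$,
\begin{equation}\label{E.Tych}
\sum_j(y-\xi^n_j(t))^{-2}\le S_n,\qquad |\psi_n(t,z)|\le\psi_n(t,y)\,e^{v_n(z-y)+S_n(z-y)^2/2}\quad\text{for all } z>f_n(t).
\end{equation}
The first bound with $y=3$ shows that $f_n\to-\infty$ locally uniformly on $[0,\infty)$. The second bound and \eqref{E.Flat} show that for all $R,\varepsilon>0$ we have $|\psi_n(R,z)|\le C_{R,\varepsilon}e^{\varepsilon z^2}$, uniformly in large $n$ and $z>f_n(R)$.

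For $t<R$, the function $\psi_n(t,\cdot)$ is the integral of $\psi_n(R,\cdot)$ against the heat kernel killed at $f_n$. This kernel is bounded by $p_{R-t}$ and converges to it. Consequently $\psi_n$ is locally bounded, $\psi_n\to\psi$ in $C^\infty_{\mathrm{loc}}([0,\infty)\times\R)$, and
\[
\psi(t,z)=\int_\R p_{R-t}(z,y)\psi(R,y)\,dy.
\]
The right side is entire in $z$ and is $O(e^{\varepsilon|z|^2+(\Imag z)^2/2(R-t)})$ for every $\varepsilon>0$. As $R$ is arbitrary, $\psi(t,\cdot)\in\mathcal E$. Hence $\psi(t,\cdot)=F_t$, where $F=\psi(0,\cdot)$.

\step{3} Next we identify the real zeros. Fix $k$. The function $\psi_n/\prod_{j\le k}(z-\xi^n_j)$ is positive and log-concave for $z>\xi^n_{k+1}$; let $w_n$ be its logarithmic derivative. Each zero moves with velocity $\partial_z^2\psi_n/(2\partial_z\psi_n)$, so
\[
\frac d{dt}\sum_{j\le k}\xi^n_j=\sum_{j\le k}w_n(t,\xi_j^n)\ge k\,w_n(t,3)\ge k\big(\partial_z\log\psi_n(t,3)-k/3\big).
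\]
Since all zeros are negative, $\xi^n_k$ is bounded on compact time intervals, uniformly in $n$.

Fix $t\ge0$, and let $(\xi_j)_{j\ge1}$ be any subsequential limit of $(\xi^n_j(t))_{j\ge1}$. By \eqref{E.Tych}, $\sum_j(3-\xi_j)^{-2}<\infty$. Concave functions that converge to finite values on a dense subset of an open interval converge on the whole interval. So $F_t/\prod_{j\le k}(z-\xi_j)$ is finite, positive and log-concave on $(\xi_{k+1},\infty)$. It follows that the $\xi_j=\xi_j(t)$ are exactly the real zeros of $F_t$, with multiplicity, and that $\xi^n_j(t)\to\xi_j(t)$. Taking $t=0$ and $k\to\infty$, we also find that $F/\prod_jE(z/x_j)$ is positive and log-concave on $\R$.

\step{4} By Lemma \ref{L.Affine}, it remains to show that $F$ is admissible. By Step 3 and the implicit function theorem, it suffices to show that the real zeros of $F_t$ are simple for $t>0$.

Suppose $z_0\in\R$ is a zero of $F_{t}$ of order $d\ge2$, and that it is the only zero in the disc $|z-z_0|\le r$. For small $\delta$ and large $n$, the function $\psi_n$ does not vanish on $[t-\delta^2,t]\times\{z_0\pm r\}$, so no $\xi^n_j$ crosses these segments. By Step 3, $F_{t-\delta^2}$ has $d$ real zeros in the disc, and by Rouch\'e's theorem it has no others there. On the other hand, as $\delta\to0$,
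\[
\delta^{-d}F_{t-\delta^2}(z_0+\delta w)\to C\,\EE(w+\mathsf N)^d
\]
locally uniformly in $w\in\mathbb C$, with $C\neq0$. The limit is a rotated Hermite polynomial, with $d$ distinct zeros on the imaginary axis. This contradicts Hurwitz's theorem.
\end{proof}

\section{Conditioned Dyson Brownian motions}\label{S3}

In this section we approximate Gibbsian ensembles by finite systems to which Proposition \ref{P.Liouville} applies (Lemma \ref{L.Approx}), and we describe their limits (Proposition \ref{P.Structure}). We write $\Delta(x)=\prod_{i<j}(x_i-x_j)$, $x_{\le N}=(x_j)_{j\le N}$ and $x_{>N}=(x_j)_{j>N}$.

\subsection{Definition and basic properties}\label{S3.1}

\begin{definition}\label{D.Dyson}
Fix an even $n$, $T>0$, $f\in C([0,T])$, $c>f(T)$ and $\varpi\in\R$. The \emph{Dyson system} with these data is obtained by weighting $n$ independent Brownian motions, started from Lebesgue measure, by
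\begin{equation}\label{E.Weight}
e^{\sum_i\mu_iX_i(0)}\,\Delta(X(T))\,\mathbf 1\{X_1>\dots>X_n>f\text{ on }[0,T],\ X_1(T)\le c\}
\end{equation}
and normalizing. A \emph{Dyson limit} with parameter $\varpi\in(-\infty,\infty]$ is a line ensemble that is non-intersecting on $(0,\infty)$ and is a weak limit of Dyson systems $X^n$ with $n\to\infty$ curves, $T_n\to\infty$ and $\varpi_n\to\varpi$.
\end{definition}

A Dyson system is a mixture of the laws $\mathsf P^{T,y,f}_\varpi$ with $y_1\le c$. Let $\phi_j$ be given by \eqref{E.Psi} with floor $f$ and terminal function $z^{n-j}\mathbf 1\{f(T)<z\le c\}$, and set $h(t,x)=\det[\phi_j(t,x_i)]_{i,j=1}^n$. By the Karlin--McGregor and Andr\'eief formulas, $h(t,x)$ is the total weight of the paths starting from $x$ at time $t$, without the exponential factor. So $X(0)$ has density proportional to $e^{\sum\mu_ix_i}h(0,x)$, and
\begin{equation}\label{E.SDEn}
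dX_i=dB_i+\partial_i\log h(t,X)\,dt\qquad\text{for } t<T,
\end{equation}
with independent Brownian motions $B_i$.

Fix $(t,x)$, and let $\psi^{(i)}(z)$ be the value of $h/h(t,x)$ when $x_i$ is replaced by $z$. Since $h$ is a determinant, for $N\le n$ and $i\ne j$ we have
\begin{equation}\label{E.Det}
\frac{h(t,z_1,\dots,z_N,x_{>N})}{h(t,x)}=\det\big[\psi^{(k)}(z_l)\big]_{k,l=1}^N,\qquad \partial_i\partial_j\log h(t,x)=-(\psi^{(i)})'(x_j)\,(\psi^{(j)})'(x_i).
\end{equation}
We will also use that the Lagrange basis polynomials $P_i$ for distinct nodes $x_k$ satisfy
\begin{equation}\label{E.Lagrange}
P_i'(x_j)P_j'(x_i)=-(x_i-x_j)^{-2}.
\end{equation}

\begin{lemma}\label{L.Basic}
The following hold for $t<T$.
\begin{enumerate}
\item[(a)] We have $h(t,x)=\Delta(x)e^{V(t,x)}$, where $V(t,\cdot)$ is smooth, symmetric and concave on $(f(t),\infty)^n$.
\item[(b)] For $i\ne j$ we have $\partial_i\partial_j\log h>0$. Solutions of \eqref{E.SDEn} are increasing in their starting point.
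\item[(c)] Fix $s<T$ and $x_2>\dots>x_n>f(s)$. Let $\psi$ be the linear combination of the $\phi_j$ with $\psi(s,z)=h(s,z,x_2,\dots,x_n)$. Then $\psi$ factors as in \eqref{E.Factor} for $t\in[s,T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The Doob transform of Brownian motion by $\Delta$ is the eigenvalue process of a Hermitian Brownian motion $H$. Therefore $h(t,x)/\Delta(x)$ is the probability that $\operatorname{diag}(x)+H(r-t)$ has spectrum in $(f(r),\infty)$ for all $r\in[t,T]$, and in $(-\infty,c]$ for $r=T$. This probability is positive and symmetric in $x$. The event is convex in $(x,H)$, so the probability is log-concave in $x$ by Pr\'ekopa's theorem. It is smooth because $h$ is smooth and antisymmetric.

(b) By (a), $\psi^{(i)}$ is $P_i$ times a positive function. Now apply \eqref{E.Det} and \eqref{E.Lagrange}. The difference of two solutions with the same noise solves a linear differential equation with positive off-diagonal coefficients, which gives monotonicity.

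(c) The killed heat kernel is totally nonnegative by the Karlin--McGregor formula, so integrating against it does not increase the number of sign changes \cite[Chapter 5]{Ka}. As $\psi(s,\cdot)$ has $n-1$ sign changes, $\psi(t,\cdot)$ vanishes at $n-1$ distinct points $\xi(t)$. The matrix $[\phi_j(t,x_i)]$ is invertible for distinct $x_i$. Hence $\psi(t,z)=C(t)h(t,z,\xi(t))$ with $C(t)\ne0$. By (a) there are no other zeros and all are simple, so they are smooth in $t$. Finally, $C(t)>0$ by continuity.
\end{proof}

\subsection{Approximation of Gibbsian ensembles}\label{S3.2}

We use two results of \cite{DSY}. For any fixed drift vector in $\R^n$, the conditioned laws of Section \ref{S1.1} are stochastically increasing in $y$ and $f$ \cite[Lemma 4.13]{DSY}. Also, $\mathsf P^{b,y,f}_\varpi\Rightarrow\mathsf P^{b,y,f}_\infty$ as $\varpi\to\infty$ \cite[Lemma 4.18]{DSY}.

\begin{lemma}\label{L.Approx}
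Let $\cL$ be $\varpi$-Gibbsian and satisfy Theorem \ref{T.Main}(a). Let $\mathcal G_n$ be the $\sigma$-algebra generated by $\{\cL_j\}_{j>n}$, and $\mathcal G=\bigcap_n\mathcal G_n$. Almost surely, the conditional law of $\cL$ given $\mathcal G$ is the law of a Dyson limit with parameter $\varpi$.
\end{lemma}
\begin{proof}
Passing to a subsequence, assume that $\cL_1(t_k)/t_k\to-\infty$ almost surely. Fix an even $n$, put $f=\cL_{n+1}$, and let $\PP'$ be the conditional law of $X=(\cL_1,\dots,\cL_n)$ given $\mathcal G_n$. For almost every realization, $X_1(t_k)/t_k\to-\infty$ under $\PP'$, and the law of $X|_{[0,b]}$ given $X(b)$ is $\mathsf P_\varpi^{b,X(b),f}$ whenever $b$ is rational or equal to some $t_k$.

We will show that $\PP'$ is a weak limit of Dyson systems with $n$ curves, time horizons tending to infinity and parameters tending to $\varpi$. The lemma then follows from reverse martingale convergence as $n\to\infty$ and a diagonal argument.

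\step{1} We find rational times $\tau_l\to\infty$ such that
\begin{equation}\label{E.Close}
(X_1(\tau_l)-f(\tau_l))/\tau_l\to0\qquad\text{in $\PP'$-probability.}
\end{equation}
Fix $\delta>0$ and $M>2$, and let $g(t)=f(t)+\lambda t$. Choose $\lambda$ so large that $g(M+1)>1+\max_{[1,M]}g$ and $\PP'(X_1(1)+\lambda<g(M+1))>1-\delta$. Then choose $T=t_k>M+1$ such that $\PP'(X_1(T)+\lambda T<g(M+1))>1-\delta$. Let $g^*=\max_{[1,T]}g$, and pick a rational $\tau\in(M,T)$ with $g(\tau)>g^*-1$.

Given their endpoints, the curves $X_i(t)+\lambda t$ on $[1,T]$ are non-intersecting Brownian bridges above $g$. On the two events above, all endpoints lie below $g^*$. By monotonicity \cite[Lemmas 2.6 and 2.7]{CH}, the curves are then dominated by $g^*$ plus $n$ non-intersecting Brownian excursions. At time $\tau$ these excursions have density proportional to $\Delta(x_1^2,\dots,x_n^2)^2\prod_ix_i^2e^{-x_i^2/2v}$, where $v=(\tau-1)(T-\tau)/(T-1)\le\tau$, see \cite{TW}. Thus $X_1(\tau)\le f(\tau)+C(n,\delta)\sqrt\tau$ with probability at least $1-3\delta$. Letting $M\to\infty$ and then $\delta\to0$ gives \eqref{E.Close}.

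\step{2} Choose $\varepsilon_l\to0$ and $c_l>f(\tau_l)$ so that the event
\[
c_l\le X_n(\tau_l)<X_1(\tau_l)\le f(\tau_l)+\varepsilon_l\tau_l
\]
has probability tending to one. Let $\nu_l$ be the law of $X(\tau_l)$ conditioned on this event, and put $\PP_l=\int\mathsf P^{\tau_l,y,f}_{\varpi_l}\nu_l(dy)$. If $\varpi\in\R$ we take $\varpi_l=\varpi$, and then $\PP_l\Rightarrow\PP'$. If $\varpi=\infty$ we take finite $\varpi_l\to\infty$ growing fast enough that $\PP_l\Rightarrow\PP'$ still holds.

Let $Y^l$ be the Dyson system with data $(n,\tau_l,f,c_l,\varpi_l)$. By monotonicity, it is dominated by $\PP_l$. In the other direction, $Y^l(t)+\varepsilon_lt$ has drifts $\mu_i-\varepsilon_l$, floor $f(t)+\varepsilon_lt$, and endpoints above $f(\tau_l)+\varepsilon_l\tau_l$. So it dominates the law $\PP^*_l$ obtained by weighting $\PP_l$ by $\exp(-\varepsilon_l\sum_i(X_i(0)-f(0)))$, because this weight changes the drifts to $\mu_i-\varepsilon_l$. The weight is at most one and tends to one in probability, so $\PP^*_l\Rightarrow\PP'$.

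We can therefore couple $X^{l,*}\sim\PP_l^*$, $Y^l$ and $X^l\sim\PP_l$ so that $X^{l,*}(t)-\varepsilon_lt\le Y^l(t)\le X^l(t)$. In any joint subsequential limit, the two outer processes are ordered and have the same law, so they coincide. Hence $Y^l\Rightarrow\PP'$.
\end{proof}

\subsection{The structure of Dyson limits}\label{S3.3}

Suppose $x_1\ge x_2\ge\cdots$ and $\sum_j(1+x_j^2)^{-1}<\infty$. A \emph{transform} of $x$ is any function
\[
m(z)=\gamma+\sum_{j\ge1}\Big(\frac1{z-x_j}+\frac{x_j}{1+x_j^2}\Big),\qquad\gamma\in\R.
\]
We put $m_N(z)=m(z)-\sum_{j\le N}(z-x_j)^{-1}$. We let $\Phi_N$ be an entire function with $\Phi_N'/\Phi_N=m_N$ that is positive on $(x_{N+1},\infty)$. If the $x_j$ are distinct, we set
\[
u_i=m_N(x_i)+\sum_{j\le N,\,j\ne i}\frac1{x_i-x_j},
\]
which does not depend on $N\ge i$. The differences $u_i-u_j$ do not depend on $\gamma$.

\begin{definition}\label{D.Gas}
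Fix $\beta\ge1$ and $\mu\in\R$. A \emph{$(\beta,\mu)$-log-gas} is a random strictly decreasing sequence $\lambda$ as above, together with a random transform $m$ of $\lambda$, with the following property. For every even $N$, the law of $\lambda_{\le N}$ given $m_N$ has density proportional to
\begin{equation}\label{E.DLR}
\mathbf 1\{z_1>\dots>z_N>\lambda_{N+1}\}\,\Delta(z)^\beta\prod_{i=1}^N\Phi_N(z_i)^\beta e^{(-1)^i\mu z_i}.
\end{equation}
\end{definition}

\begin{proposition}\label{P.Structure}
A Dyson limit $X$ with parameter $\varpi$ can be realized so that the following hold.
\begin{enumerate}
\item[(a)] Almost surely, $\sum_j(X_1(t)+1-X_j(t))^{-2}$ converges locally uniformly on $[0,\infty)$.
\item[(b)] There are independent Brownian motions $B_i$, in a filtration to which $X$ is adapted, such that $d(X_i-X_j)=d(B_i-B_j)+(u_i-u_j)\,dt$ for $t>0$. Here $u_i-u_j$ is computed from $X(t)$.
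\item[(c)] If $\varpi\in\R$, then $X(0)$ is a $(1,\sqrt2\,\varpi)$-log-gas. If $\varpi=\infty$, then $X_{2j-1}(0)=X_{2j}(0)$ for all $j$, and $(X_{2j}(0))_{j\ge1}$ is a $(4,0)$-log-gas.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $X^n\Rightarrow X$ be as in Definition \ref{D.Dyson}, with functions $h^n$ and Brownian motions $B^n$. Steps 1--3 find the limit of $h^n$ in its first $N$ variables. Steps 4 and 5 deduce the proposition.

\step{1} We introduce two families of tight variables. For even $M$, let $\mathbf e_M$ be the vector whose first $M$ entries are $1$ and whose other entries are $0$. The process
\[
h^n(s,X^n(s)+\mathbf e_M)/h^n(s,X^n(s))
\]
is a positive local martingale. Its mean at $s=0$ is at most one, since $\mu_1+\dots+\mu_M=0$. So its supremum $\Lambda^n_M$ is tight in $n$.

For $R\in\mathbb N$, let $K^n_R$ be the least integer $K\ge0$ such that $\PP(X^n_1(2R)\ge-K\mid X^n(s))\ge1/2$ for all $s\le R$. Doob's inequality gives $\PP(K^n_R>K)\le2\,\PP(X_1^n(2R)<-K)$, so $K^n_R$ is also tight.

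After passing to a subsequence and using Skorohod's theorem, we may assume that $X^n$, $B^n$ and all $\Lambda^n_M$, $K^n_R$ converge almost surely. Fix such an outcome and any sequence $s_n\to s\in[0,\infty)$. Write $x^n=X^n(s_n)$ and $x=X(s)$. For $N\ge1$ put
\[
\Theta^n_N(z_1,\dots,z_N)=h^n(s_n,z,x^n_{>N})/\Delta(z).
\]
By Lemma \ref{L.Basic}(a), this function is symmetric and log-concave on $(x^n_{N+1},\infty)^N$. We claim that $\sum_j(1+x_j^2)^{-1}<\infty$, and that every subsequence has a further subsequence along which
\begin{equation}\label{E.Theta}
C^n_N\,\Theta^n_N(z)\to\prod_{i=1}^N\Phi_N(z_i)\qquad\text{in } C^\infty_{\mathrm{loc}}(\R^N)\text{ for all } N,
\end{equation}
for some transform $m$ of $x$ and constants $C_N^n>0$.

\step{2} Fix $y_1>\dots>y_N>x_1$, and let $y'$ be $y$ with one entry deleted. We check that Proposition \ref{P.Liouville} applies, after normalization and with $s_n$ as the origin of time, to $\psi_n(z)=h^n(s_n,z,y',x^n_{>N})$. The factorization \eqref{E.Factor} is Lemma \ref{L.Basic}(c).

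Take an even $M\ge N$ and $L\ge1$ with $x_M+L>y_1$, and set $a=x_1+L+2$. The partial derivatives of a symmetric concave function are ordered oppositely to its arguments. Using this and concavity, at the point $x^n_{\le M}+L\mathbf e_M$ we have
\[
M\,\partial_1\log\Theta^n_M\le\sum_{i\le M}\partial_i\log\Theta_M^n\le\log\Lambda_M^n.
\]
By Lemma \ref{L.Basic}(b) and concavity in the first variable, for large $n$,
\[
(\log\psi_n)'(a)\le\partial_1\log h^n(s_n,a,x^n_2+L,\dots,x^n_M+L,x^n_{>M})\le M+M^{-1}\log\Lambda^n_M.
\]
This is the required upper bound.

For the lower bound, take an integer $R>s$ and put $r=2R-s_n$. Let $Y$ solve \eqref{E.SDEn} from $(a,y',x^n_{>N})$ at time $s_n$. Raising the starting point of the top bridge on $[s_n,2R]$ preserves non-intersection. So for $\theta\ge0$ and large $n$,
\[
\frac{\psi_n(a+\theta)}{\psi_n(a)}\ge\EE\,\frac{p_r(a+\theta,Y_1(2R))}{p_r(a,Y_1(2R))}\ge\frac12\exp\Big(-\frac{\theta(K^n_R+|a|)}R-\frac{\theta^2}{2R}\Big).
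\]
The second inequality uses Lemma \ref{L.Basic}(b) and the fact that $Y$ starts above $x^n$. As $R$ is arbitrary, \eqref{E.Lower} holds.

\step{3} Proposition \ref{P.Liouville} shows that $\sum_j(1+x_j^2)^{-1}<\infty$. Let $\Phi^\circ_N$ correspond to the transform with $\gamma=0$, and let $P_i$ be the Lagrange polynomials for the nodes $y$. Along a subsequence, the functions $\psi^{(i)}$ in \eqref{E.Det}, based at $(y,x^n_{>N})$, converge in $C^\infty_{\mathrm{loc}}(\R)$ to
\[
P_i(z)\,e^{v_i(z-y_i)}\,\Phi_N^\circ(z)/\Phi^\circ_N(y_i),\qquad1\le i\le N,
\]
for some $v_i\in\R$. Hence a multiple of $\Theta^n_N$ converges in $C^\infty_{\mathrm{loc}}(\R^N)$ to $A(z)\prod_i\Phi^\circ_N(z_i)$, where
\[
A(z)=\det\big[P_i(z_j)e^{v_i(z_j-y_i)}\big]_{i,j=1}^N\big/\Delta(z).
\]
The function $\Theta^n_N$ stays log-concave after division by $\prod_{i\le N<j\le k}(z_i-x^n_j)$. Letting $n\to\infty$ and then $k\to\infty$ shows that $\log A$ is concave near $y$. It is affine along each coordinate line through $y$. So its Hessian at $y$ is semidefinite with zero diagonal, and must vanish. The computation in \eqref{E.Det} and \eqref{E.Lagrange} gives
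\[
0=\partial_i\partial_j\log A(y)=\frac{e^{(v_i-v_j)(y_j-y_i)}-1}{(y_i-y_j)^2}.
\]
Thus all $v_i$ are equal, which proves \eqref{E.Theta} with a constant $\gamma$ that might depend on $N$. To see that it does not, take any $N'>N$ with $x_{N'}>x_{N'+1}$ and substitute $z_j=x^n_j$ for $N<j\le N'$ in $\Theta^n_{N'}$. This proves the claim.

\step{4} By \eqref{E.Theta},
\[
-(\log\Theta^n_1)''(x^n_1+1)\to\sum_{j\ge2}(x_1+1-x_j)^{-2}.
\]
The limit does not involve $\gamma$, so no subsequence is needed. Since $s_n\to s$ was arbitrary, the right side is continuous in $s$, and Dini's theorem gives (a).

For $s>0$ the $x_j$ are distinct, and \eqref{E.Theta} gives $(\partial_i-\partial_j)\log h^n(s_n,x^n)\to u_i-u_j$ in the same way. So the differences of the drifts in \eqref{E.SDEn} converge locally uniformly on $(0,\infty)$. The increments of $B^n$ are independent of the past of $(X^n,B^n)$, and this passes to the limit. We obtain (b).

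\step{5} Now take $s_n=0$. The variables $(\log\Theta_1^n)'(x^n_1+1)$ are almost surely bounded, hence tight. Adding them to the Skorohod representation, we may assume that \eqref{E.Theta} holds along the whole sequence, for a random transform $m$.

Let $N$ be even. The law $\pi^n$ of $x^n_{\le N}$ given $x^n_{>N}$ has a log-concave density proportional to
\[
\mathbf 1\{z_1>\dots>z_N>x^n_{N+1}\}\,\Delta(z)\,\Theta^n_N(z)\prod_{i\le N/2}e^{-\sqrt2\varpi_n(z_{2i-1}-z_{2i})}.
\]
If $\varpi\in\R$, a multiple of this function converges to \eqref{E.DLR} with $\beta=1$. If $\varpi=\infty$, use the variables $\lambda_i=z_{2i}$ and $r_i=\sqrt2\varpi_n(z_{2i-1}-z_{2i})$. Then a multiple converges to
\[
\mathbf 1\{\lambda_1>\dots>\lambda_{N/2}>x_{N+1}\}\,\Delta(\lambda)^4\prod_{i\le N/2}\Phi_N(\lambda_i)^2\,r_ie^{-r_i}\mathbf 1\{r_i>0\}.
\]
In both cases the unnormalized mass of each compact set of values of $z$ stays bounded. If the limit were not integrable, Fatou's lemma would force $\pi^n$ to give vanishing mass to every compact set. Since $x^n_{\le N}$ is tight, this has probability zero. Log-concave functions that converge almost everywhere to a function with finite positive integral have uniform exponential tails, and so they converge in $L^1$. Thus $\pi^n$ converges almost surely to the normalized limit.

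Finally, $m_N$ is determined by $x_{>N}$ and $m_N(x_{N+1}+1)$. These are the limits of $x^n_{>N}$ and $\partial_1\log\Theta^n_N((x^n_{N+1}+1)\mathbf e_N)$, which are functions of $x^n_{>N}$. Testing against bounded continuous functions shows that $\lim\pi^n$ is the law of $x_{\le N}$ given $m_N$. This proves (c), where for $\varpi=\infty$ the transform of $(x_{2j})_{j\geq1}$ is $m/2$.
\end{proof}

\section{Distribution at the origin}\label{S4}

In this section we show that a log-gas is determined by two parameters.

\begin{proposition}\label{P.Gas}
For every $(\beta,\mu)$-log-gas there are random variables $\sfa>0$ and $\fc\in\R$ such that almost surely
\begin{equation}\label{E.Rigid}
\lambda_j=\fc-\sfa^{-1/3}(3\pi j/2)^{2/3}+o(1)\qquad\text{as } j\to\infty.
\end{equation}
If two $(\beta,\mu)$-log-gases have the same deterministic $(\sfa,\fc)$, then their sequences $\lambda$ have the same law.
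\end{proposition}

\subsection{Loop equations}\label{S4.1}

For $\Imag z>0$ we have the standard bounds
\begin{equation}\label{E.Herglotz}
\sum_j|z-\lambda_j|^{-2}\le\frac{|m(z)|}{\Imag z},\qquad|m(z)|\le C|m(\im)|\frac{1+|z|^2}{\Imag z}.
\end{equation}
No moments are assumed in Definition \ref{D.Gas}. We therefore let $\|\cdot\|_p$ be the $L^p$ norm under the equivalent probability measure with density proportional to $e^{-|m(\im)|^2}$. By \eqref{E.Herglotz}, all $\|m(z)\|_p$ are finite. Define
\[
Q(z)=m(z)^2+\Big(1-\frac2\beta\Big)m'(z)+\frac{2\mu}\beta\sum_{j\ge1}\frac{(-1)^j}{z-\lambda_j}.
\]
The alternating sum is bounded by $\int_\R|z-x|^{-2}dx=\pi/\Imag z$. Hence
\begin{equation}\label{E.Qm}
|Q(z)-m(z)^2|\le C(1+|m(z)|)/\Imag z.
\end{equation}
We write $Q[\cdot,\cdot]$ and $Q[\cdot,\cdot,\cdot]$ for divided differences.

\begin{lemma}\label{L.Loop}
Fix $\eta_0>0$ and an even $p$. There is a constant $C$ such that, whenever $\Imag z\ge\eta_0$ and $r\ge2|z|$,
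\[
r^2\,\|Q[z,\im r,2\im r]\|_p\le\frac C{\Imag z}\big(1+\|m(z)\|_p+\|m(\im r)\|_p+\|m(2\im r)\|_p\big).
\]
\end{lemma}
\begin{proof}
For a smooth $\varphi:\R\to\mathbb C$ put
\[
D_\varphi=\sum_i\Big[\varphi'(\lambda_i)+\big(\beta u_i+(-1)^i\mu\big)\varphi(\lambda_i)\Big].
\]
Let $\partial_\varphi=\sum_i\varphi(\lambda_i)\partial_{\lambda_i}$, acting on $m$ by $\partial_\varphi m(w)=\sum_i\varphi(\lambda_i)(w-\lambda_i)^{-2}$. Let $\Gamma$ be $e^{-|m(\im)|^2}$ times a polynomial in finitely many values of $Q$ and $\overline Q$. If $\varphi$ has compact support, then
\begin{equation}\label{E.IBP}
\EE[D_\varphi\Gamma+\partial_\varphi\Gamma]=0.
\end{equation}
To see this, integrate by parts in \eqref{E.DLR} on the event that $\lambda_{N+1}$ lies below the support of $\varphi$, and let $N\to\infty$. The domination needed for this limit comes from the identity
\begin{equation}\label{E.Sym}
\sum_iu_i\varphi(\lambda_i)=\sum_i(m(\im)-\alpha_i)\varphi(\lambda_i)+\sum_{i<j}\alpha_i^2\alpha_j^2\,\frac{\varphi(\lambda_i)\alpha_i^{-2}-\varphi(\lambda_j)\alpha_j^{-2}}{\alpha_i-\alpha_j},\qquad\alpha_i=\frac1{\im-\lambda_i}.
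\end{equation}
Indeed, suppose $|\varphi(x)|\le C(1+|x|)^{-3}$ and $|\varphi'(x)|\le C(1+|x|)^{-4}$. Then $(\im-x)^2\varphi(x)$ is Lipschitz in the chordal metric. So the last quotient in \eqref{E.Sym} is bounded, and $|D_\varphi|\le C'(1+|m(\im)|)^2$. By a smooth cutoff and dominated convergence, \eqref{E.IBP} extends to all such $\varphi$, with $D_\varphi$ defined through \eqref{E.Sym}.

Now take $\varphi(x)=r^2/((z-x)(\im r-x)(2\im r-x))$. We claim that $D_\varphi=\frac\beta2r^2Q[z,\im r,2\im r]$. If $m$ has finitely many poles, this holds because $m(w)^2+m'(w)-\sum_i2u_i/(w-\lambda_i)$ is constant in $w$. The general case follows by truncating the sequence $\lambda$ while keeping $m(\im)$ fixed.

Write $D=D_\varphi$, $\eta=\Imag z$ and $M=1+|m(z)|+|m(\im r)|+|m(2\im r)|$. Since $|\varphi|\le1/\eta$, \eqref{E.Herglotz} gives
\[
|\partial_\varphi D|+|\partial_\varphi\overline D|\le CM^2/\eta^2,\qquad\big|\partial_\varphi|m(\im)|^2\big|\le2|m(\im)|^2/\eta.
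\]
Apply \eqref{E.IBP} with $\Gamma=\overline D|D|^{p-2}e^{-|m(\im)|^2}$. H\"older's inequality yields $\|D\|_p^2\le C\|M\|_p^2/\eta^2+C\|D\|_p/\eta$, which proves the lemma.
\end{proof}

\begin{lemma}\label{L.Local}
There are random $\sfa>0$ and $\fc\in\R$ such that almost surely, for every $\eta_0>0$,
\[
m(z)=-\sqrt{\sfa(z-\fc)}+O\big(|z|^{1/4}/\Imag z\big)\qquad\text{as } |z|\to\infty\text{ with }\Imag z\ge\eta_0.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1.} We begin on the imaginary axis. Let $z_k=\im2^k$. In this step all $O(\cdot)$ bounds are in $\|\cdot\|_p$, for every $p$. Suppose that $m(z_k)=O(2^{\rho k})$ for some $\rho\in[0,1]$. Lemma \ref{L.Loop} gives
\[
Q[z_{k+1},z_{k+2}]-Q[z_k,z_{k+1}]=O(2^{(\rho-2)k}).
\]
So $Q[z_k,z_{k+1}]$ converges to a complex random variable $\sfa$, and the increments of $Q(z_k)-\sfa z_k$ are $O(2^{(\rho-1)k})$. By \eqref{E.Herglotz} we may start with $\rho=1$. This gives $Q(z_k)=O(2^k)$, and then \eqref{E.Qm} allows $\rho=1/2$. For any allowed $\rho<1$ the increments are summable, so there is a random $\sfb$ with
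\begin{equation}\label{E.Axis}
Q(z_k)=\sfa z_k+\sfb+O(2^{(\rho-1)k}).
\end{equation}

\step{2} Let $\Imag z\ge\eta_0/2$ and $|z|\ge1$. Apply Lemma \ref{L.Loop} with $r=2^k\in[2|z|,4|z|)$. Second divided differences vanish on affine functions, so \eqref{E.Qm} and \eqref{E.Axis} give
\[
\|m(z)^2-\sfa z-\sfb\|_p\le C\big(|z|^{1/2}+\|m(z)\|_p\big)/\Imag z.
\]
This implies $\|m(z)\|_p\le C|z|^{1/2}$, and so the right side is at most $C|z|^{1/2}/\Imag z$. Take $p=12$. By Fubini's theorem, the function $|z|^{-9}(\Imag z)^{12}|m(z)^2-\sfa z-\sfb|^{12}$ is almost surely integrable over this region. The sub-mean value inequality then shows that almost surely
\begin{equation}\label{E.Square}
m(z)^2=\sfa z+\sfb+O\big(|z|^{3/4}/\Imag z\big)\qquad\text{as }|z|\to\infty\text{ with }\Imag z\ge\eta_0.
\end{equation}

\step{3} We show that $\sfa>0$ and $\sfb\in\R$. For large $|z|$ in the sector $|\arg z|\le\pi/4$, the function $m$ is analytic and $O(|z|)$. On the upper boundary ray $m^2=\sfa z+\sfb+o(1)$, and on the lower one $m^2=\overline{\sfa}z+\overline{\sfb}+o(1)$. Apply the Phragm\'en--Lindel\"of principle and Lindel\"of's theorem, first to $m^2/z$ and then to $m^2-\sfa z$. It follows that $\sfa$ and $\sfb$ are real, and that $m(x)^2=\sfa x+\sfb+o(1)$ as $x\to+\infty$. In particular $\sfa\ge0$.

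The variable $\sfa=\lim_{y\to\infty}m_N(\im y)^2/(\im y)$ is a function of each $m_N$. So if $\PP(\sfa=0)>0$, conditioning gives a log-gas with $\sfa\equiv0$. Since \eqref{E.DLR} with $N=2$ is integrable, the decreasing function $m_2$ is negative somewhere on $(\lambda_3,\infty)$. Hence $\sfb=\lim_{x\to\infty}m(x)^2>0$. With $\sfa\equiv0$, \eqref{E.Qm} and \eqref{E.Axis} allow $\rho=0$, and then they give $\sup_k2^k\|m(z_k)^2-\sfb\|_2<\infty$. However, $|\operatorname{Re}m(z_k)|\to\sqrt{\sfb}$ and
\[
2^k|\Imag m(z_k)|=\sum_j\frac{4^k}{4^k+\lambda_j^2}\to\infty.
\]
So $2^k|\Imag(m(z_k)^2)|\to\infty$ almost surely, contradicting Fatou's lemma. Thus $\sfa>0$.

Put $\fc=-\sfb/\sfa$ and $\widehat m(z)=-\sqrt{\sfa(z-\fc)}$. By \eqref{E.Square}, $(m/\widehat m)^2\to1$. The region $\{\Imag z\geq\eta_0,\ |z|\geq R\}$ is connected and $\Imag m<0$ there, so $m/\widehat m\to1$. Dividing $m^2-\widehat m^2$ by $m+\widehat m$ completes the proof.
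\end{proof}

\subsection{Proof of Proposition \ref{P.Gas}}\label{S4.2}

We first prove \eqref{E.Rigid}. Let $\mathcal N(x)=\#\{j:\lambda_j>x\}$. On the upper half-plane let $\vartheta=\Imag\log\Phi_0$, with the branch that vanishes on $(\lambda_1,\infty)$. Then $\vartheta(x+\im0)=\pi\mathcal N(x)$ for $x\notin\{\lambda_j\}$.

Fix $\eta\in(0,1)$. Integrate Lemma \ref{L.Local} along the broken line through $\im$, $\im|x|$, $x+\im|x|$ and $x+\im\eta$. As $x\to-\infty$, we obtain
\[
\Big|\vartheta(x+\im\eta)-\tfrac23\sqrt{\sfa}\,(\fc-x)^{3/2}\Big|\le C\eta\sqrt{\sfa|x|}+O(|x|^{1/4}\log|x|).
\]
Next, with $v_j=\eta/(x-\lambda_j)$,
\[
\vartheta(x+\im\eta)-\pi\mathcal N(x)=\int_0^\eta\operatorname{Re}m(x+\im y)\,dy=\eta\operatorname{Re}m(x+\im\eta)+\sum_j\Big(\arctan v_j-\frac{v_j}{1+v_j^2}\Big).
\]
The last sum is bounded in absolute value by $C\sum_jv_j^2/(1+v_j^2)=C\eta|\Imag m(x+\im\eta)|$. By Lemma \ref{L.Local}, the whole expression is at most $C\eta\sqrt{\sfa|x|}$ in absolute value for large $|x|$. The constants $C$ here are absolute and $\eta$ is arbitrary. Therefore
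\[
\pi\mathcal N(x)=\tfrac23\sqrt{\sfa}\,(\fc-x)^{3/2}+o(|x|^{1/2}),
\]
which is equivalent to \eqref{E.Rigid}.

For uniqueness, take two independent log-gases with the same deterministic $(\sfa,\fc)$. Call the first $(\lambda,m)$, and let $(\tilde\lambda,\tilde m)$ be the second translated upwards by $\varepsilon>0$. By \eqref{E.Rigid}, the event $\Omega_N=\{\lambda_j\le\tilde\lambda_j\text{ for all }j>N\}$ has probability tending to one. We also have
\[
\tilde m_N(z)-m_N(z)=\sum_{j>N}\frac{\tilde\lambda_j-\lambda_j}{(z-\tilde\lambda_j)(z-\lambda_j)}.
\]
Indeed, the two sides have the same derivative, and by Lemma \ref{L.Local} and \eqref{E.Rigid} both tend to $0$ as $z\to\im\infty$. So on $\Omega_N$ the ratio $\tilde\Phi_N/\Phi_N$ is nondecreasing on $(\tilde\lambda_{N+1},\infty)$.

The function $\prod_{i<j}(z_i-z_j)_+^\beta$ is log-supermodular. Hence on $\Omega_N$ the two densities \eqref{E.DLR} satisfy $\pi(z\wedge z')\tilde\pi(z\vee z')\ge\pi(z)\tilde\pi(z')$. By the Holley--Preston inequality \cite{KR}, $\tilde\pi$ stochastically dominates $\pi$. Letting $N\to\infty$ and then $\varepsilon\to0$, we find that each finite-dimensional marginal of the first log-gas is dominated by that of the second. By symmetry they are equal. \qed

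\section{Evolution away from the origin}\label{S5}

In this section we show that a Gibbsian Dyson limit is determined by its law at time $0$. We treat the gaps first, and then the common motion of the curves.

\begin{lemma}\label{L.Gaps}
Let $X$ be a Dyson limit. The joint law of $X(0)$ and the gaps $\{X_i-X_{i+1}\}_{i\ge1}$ is determined by the law of $X(0)$.
\end{lemma}
\begin{proof}
Realize $X$ as in Proposition \ref{P.Structure} and set $Y_i=X_i-\frac12(X_1+X_2)+\frac12(B_1+B_2)$. Let $\tilde Y$ be the $N$-particle Dyson Brownian motion
\[
d\tilde Y_i=dB_i+\sum_{j\le N,\,j\ne i}\frac{dt}{\tilde Y_i-\tilde Y_j},\qquad\tilde Y(0)=Y_{\le N}(0).
\]
This equation has a unique strong solution, which is non-intersecting for $t>0$ even if some starting points coincide \cite[Section 4.3]{AGZ}. We show that the gaps of $\tilde Y$ converge in probability to those of $Y$ as $N\to\infty$, uniformly on any interval $[0,T]$. This suffices because $B$ is independent of $X(0)$. Below, It\^o's formula is applied from a time $s>0$, after which we let $s\downarrow0$.

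\step{1} We pass to coordinates in which the system is summable. Let $m^t$ be the transform of $Y(t)$ with $m^t_2(Y_1)+m^t_2(Y_2)=0$. Then $u_1+u_2=0$, and so $dY_i=dB_i+u_i\,dt$ for $t>0$. By Proposition \ref{P.Structure}(c), $Y_2>Y_3$ on all of $[0,\infty)$. Together with part (a) of that proposition, this shows that $m^t(z)$ is jointly continuous for $z>Y_1(t)$, and that $m^t(z)/z\to0$ and $(m^t)'(z)\to0$ as $z\to+\infty$, uniformly in $t\le T$.

Let $Z$ solve $\dot Z=m^t(Z)$ with $Z(0)=Y_1(0)+L$, and put
\[
a_i=(Z-Y_i)^{-1},\qquad b_i=a_i^2,\qquad S=\sum_{i\ge1}b_i,\qquad\tau=T\wedge\inf\{t:S(t)\ge1\}.
\]
By the above, $\PP(\tau=T)\to1$ as $L\to\infty$. So it is enough to fix $L$ and work on $[0,\tau]$. The identity $(Y_i-Y_j)^{-1}-a_j=a_j^2/(a_i-a_j)$ and It\^o's formula give, for $i\le N$,
\begin{equation}\label{E.b}
db_i=2b_i^{3/2}dB_i+(F_i(b)+R_i)\,dt,
\end{equation}
where
\[
F_i(b)=b_i^2+\sum_{j\le N,\,j\ne i}\frac{2a_i^3a_j^2}{a_i-a_j},\qquad R_i=\sum_{j>N}\frac{2a_i^3a_j^2}{a_i-a_j}\ge0.
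\]
Note that $\sum_{i\le N}F_i=(\sum_{i\le N}b_i)^2$. Define $\tilde b_i=(\tilde Z-\tilde Y_i)^{-2}$, where $\tilde Z(0)=Z(0)$ and $d\tilde Z/dt=\sum_{j\le N}(\tilde Z-\tilde Y_j)^{-1}$. Then $\tilde b$ solves \eqref{E.b} with $R_i=0$ and the same initial values.

\step{2} We claim that
\begin{equation}\label{E.R}
\varepsilon_N:=\EE\int_0^\tau\sum_{i\le N}R_i\,dt\to0\qquad\text{as }N\to\infty.
\end{equation}
Summing \eqref{E.b} over $i\le N$ shows that $\varepsilon_N\to\EE[S(\tau)-S(0)-\int_0^\tau S^2dt]$.

Let $\theta$ be smooth, with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Put $\chi(b)=\int_0^b\theta(v/\delta)\,dv$ and $\theta_i=\theta(b_i/\delta)$. Before time $\tau$, only indices $i\le1/\delta$ contribute to $\sum_i\chi(b_i)$. The drift of this sum is
\[
\sum_i\big(\theta_i+2b_i\chi''(b_i)\big)b_i^2+2\sum_{i<j}b_ib_j\,\frac{a_i\theta_i-a_j\theta_j}{a_i-a_j}.
\]
The map $a\mapsto a\theta(a^2/\delta)$ is Lipschitz and $b\chi''(b)$ is bounded, both uniformly in $\delta$. So the drift is bounded by $CS^2$ and converges to $S^2$ as $\delta\to0$. Hence $\EE[S(\tau)-S(0)]=\EE\int_0^\tau S^2dt$, which proves \eqref{E.R}.

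\step{3} We conclude with an $\ell^1$ estimate. For $i\ne j$ and $r=a_j/a_i$,
\[
\frac{\partial F_i}{\partial b_j}=b_i\,\frac{2-r}{(1-r)^2}\ge-\frac{b_i}4,\qquad\text{while}\qquad\sum_{i\le N}\frac{\partial F_i}{\partial b_j}=2\sum_{i\le N}b_i.
\]
Therefore $\partial F_j/\partial b_j+\sum_{i\ne j}|\partial F_i/\partial b_j|\le\frac52\sum_{i\le N}b_i$. Let $D=\sum_{i\le N}|b_i-\tilde b_i|$. Integrating along the segment from $\tilde b$ to $b$, we get
\[
\sum_{i\le N}\operatorname{sgn}(b_i-\tilde b_i)\big(F_i(b)-F_i(\tilde b)\big)\le5D\qquad\text{whenever } S\le1\text{ and } D\le1.
\]
Fix $\delta\in(0,1)$ and let $\tau'=\tau\wedge\inf\{t:D(t)\ge\delta\}$. Since $b^{3/2}$ is locally Lipschitz, $b_i-\tilde b_i$ has no local time at zero. Tanaka's formula and Gronwall's inequality give $\EE D(\tau')\le e^{5T}\varepsilon_N$. Thus $\PP(\sup_{[0,\tau]}D\ge\delta)\to0$. As $Y_i-Y_{i+1}=b_{i+1}^{-1/2}-b_i^{-1/2}$, and likewise for $\tilde Y$, the gaps converge.
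\end{proof}

\begin{proposition}\label{P.Unique}
Let $X$ and $\tilde X$ be Dyson limits with parameter $\varpi$ that satisfy the resampling property of Definition \ref{D.Gibbs} for $n=2$ and all $b\in\mathbb N$. If $X(0)\overset d=\tilde X(0)$, then $X\overset d=\tilde X$.
\end{proposition}
\begin{proof}
By Lemma \ref{L.Gaps}, we can couple the ensembles so that $X_i=\tilde X_i+g$ for all $i$, where $g$ is a random continuous function with $g(0)=0$.

The weight \eqref{E.Weight} is a log-concave function of the paths. By Pr\'ekopa's theorem, the increment $X^n(t)-X^n(0)$ of a Dyson system has density $e^{-|v|^2/2t}$ times a log-concave function of $v$. The Brascamp--Lieb inequality \cite{BL} gives
\[
\operatorname{Var}\Big(\frac1k\sum_{i\le k}\big(X^n_i(t)-X^n_i(0)\big)\Big)\le\frac tk.
\]
This bound passes to $X$ and $\tilde X$ by Fatou's lemma. So $\operatorname{Var}g(t)\le4t/k$ for all $k$, and $g$ is deterministic.

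Fix $b\in\mathbb N$ and condition on $X$ outside $\{1,2\}\times[0,b)$. Let $\nu=\mathsf P_\varpi^{b,(X_1(b),X_2(b)),-\infty}$, and let $\nu^g$ be its image when $g-g(b)$ is added to both curves. The two resampling properties say that $\nu$ and $\nu^g$ agree after conditioning on the event $\{X_2>X_3\}$, which has positive probability under both. Under $\nu$, the sum of the two curves is a reversed Brownian motion independent of their difference. Suppose $g$ is not constant on $[0,b]$. By the Cameron--Martin theorem, either $\nu^g$ and $\nu$ are singular, or $d\nu^g/d\nu$ is a nondegenerate lognormal variable. In neither case can the measures be proportional on a set of positive measure. Hence $g\equiv0$.
\end{proof}

\section{Proofs of the main results}\label{S6}

\begin{proof}[Proof of Theorem \ref{T.Main}]
Assume (b). Proposition \ref{P.Input}(b) and (c) give the last two assertions of the theorem, and hence (a).

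Assume (a), and let $\PP^\omega$ be the conditional law of $\cL$ given $\mathcal G$. By Lemma \ref{L.Approx}, it is almost surely the law of a Dyson limit. Since $\mathcal G\subset\mathcal G_2$, it also has the resampling property for $n=2$ and $b\in\mathbb N$. By Propositions \ref{P.Structure}(c) and \ref{P.Gas}, there are $\sigma>0$ and $\fc\in\R$ for which \eqref{E.Param} holds almost surely. These variables are $\mathcal G$-measurable, so they are constant under $\PP^\omega$.

Say that a law has \emph{type} $(\sigma,\fc)$ if it is the law of a Dyson limit with parameter $\varpi$, has the above resampling property, and satisfies \eqref{E.Param} with these deterministic values. By Propositions \ref{P.Structure}(c), \ref{P.Gas} and \ref{P.Unique}, there is at most one law of each type.

To identify this law, fix $(\sigma,\fc)$ and apply the preceding argument to $\cL^{\varpi;\sigma,\fc}$. By Proposition \ref{P.Input}, this ensemble is $\varpi$-Gibbsian and satisfies (a), and almost all of its conditional laws have type $(\sigma,\fc)$. They therefore coincide, and so the law of $\cL^{\varpi;\sigma,\fc}$ is the unique law of this type. Returning to $\cL$, we conclude that $\PP^\omega$ is the law of $\cL^{\varpi;\sigma(\omega),\fc(\omega)}$. This proves (b).
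\end{proof}

\begin{proof}[Proof of Corollary \ref{C.Main}]
In (a), Theorem \ref{T.Main} applies with $\sigma=1$. The law of $\cL-\fc$ given $\fc$ is then that of $\hsl$.

In (b), each limit point has the form $\hsl+\fc$ with $\hsl_1(t_0)+\fc\overset d=\hsl_1(t_0)$. By independence, the characteristic function of $\fc$ equals one near the origin. So $\fc=0$.

For (c), any component in a convex decomposition is absolutely continuous with respect to the law of $\hsl$. It thus satisfies Theorem \ref{T.Main}(a), as well as \eqref{E.Param} with $(\sigma,\fc)=(1,0)$. So it is the law of $\hsl$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.KPZ}]
We use \cite[Theorems 1.4 and 1.5]{DS}, which hold for fixed $\alpha>0$ and for $\alpha=\mu T^{-1/3}$ with any $\mu\in\R$. They state that $\mathfrak H^{T,\alpha}$ is tight, and that each limit point $\mathfrak H$ is Gibbsian, with parameter $\infty$ in the first case and $2^{-1/2}\mu$ in the second. They also give, for each $\varepsilon>0$, a constant $C_\varepsilon$ with
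\[
\PP\big(|\mathfrak H_1(t)+t^2/2|\le\varepsilon t+C_\varepsilon\big)\ge1-\varepsilon\qquad\text{for all } t\ge0.
\]
Theorem \ref{T.Main} applies with $\sigma=2^{-1/6}$. It shows that $\mathfrak H$ has the law of
\[
2^{-1/3}\hsa_i(2^{-1/3}t)-t^2/2+\fc
\]
for an independent $\fc$, where $\varpi=\infty$ or $\varpi=2^{-1/3}\mu$. This proves the claim in Remark \ref{R.KPZ}.

By \cite{IMS} (see Theorem 1.7 there and the discussion preceding it, with $\omega=\alpha-1/2$), the variable $2^{1/3}\mathfrak H^{T,\alpha}_1(0)$ converges weakly for fixed $\alpha>0$ and for $\mu\ge0$. The limits are, respectively, the GSE Tracy--Widom law and the Baik--Rains crossover law with parameter $2^{-1/3}\mu$. These are the laws of $\hsa_1(0)$, see \cite{BBCS} and \cite[Remark 1.8 and Theorem 1.26]{DSY}. As in Corollary \ref{C.Main}(b), it follows that $\fc=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} A.~Aggarwal and J.~Huang, \emph{Strong characterization for the Airy line ensemble}, Invent. Math. (2025), arXiv:2308.11908.

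\bibitem{AGZ} G.~Anderson, A.~Guionnet, and O.~Zeitouni, \emph{An introduction to random matrices}, Cambridge University Press, 2010.

\bibitem{As} T.~Assiotis, \emph{Uniqueness for DLR equations of $\mathsf{Sine}_\beta$}, arXiv:2609.06832 (2026).

\bibitem{AL} T.~Assiotis and F.~Li, \emph{Infinite-dimensional Dyson Brownian motion(s)}, arXiv:2609.26386 (2026).

\bibitem{BBCS} J.~Baik, G.~Barraquand, I.~Corwin, and T.~Suidan, \emph{Pfaffian Schur processes and last passage percolation in a half-quadrant}, Ann. Probab. \textbf{46} (2018), 3015--3089.

\bibitem{BR} J.~Baik and E.~M.~Rains, \emph{The asymptotics of monotone subsequences of involutions}, Duke Math. J. \textbf{109} (2001), 205--281.

\bibitem{BH} P.~Bourgade and J.~Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617 (2026).

\bibitem{BMP} P.~Bourgade, K.~Mody, and M.~Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. \textbf{390} (2022), 1017--1079.

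\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{CH} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014), 441--508.

\bibitem{DDY} S.~Das, E.~Dimitrov, and Z.~Yang, \emph{Pinning in non-critical half-space geometric last passage percolation}, arXiv:2603.24616 (2026).

\bibitem{DS} S.~Das and C.~Serio, \emph{The half-space KPZ line ensemble and its scaling limit}, arXiv:2506.07939 (2025).

\bibitem{DZ} D.~Dauvergne and L.~Zhang, \emph{The directed landscape in half-space}, arXiv:2604.10020 (2026).

\bibitem{DM} E.~Dimitrov and K.~Matetski, \emph{Characterization of Brownian Gibbsian line ensembles}, Ann. Probab. \textbf{49} (2021), 2477--2529.

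\bibitem{DSY} E.~Dimitrov, C.~Serio, and Z.~Yang, \emph{The pinned half-space Airy line ensemble}, arXiv:2601.04546 (2026).

\bibitem{DY} E.~Dimitrov and Z.~Yang, \emph{Half-space Airy line ensembles}, arXiv:2505.01798 (2025).

\bibitem{HY} J.~Huang and Z.~Yang, \emph{Concentration of the half-space Airy line ensembles}, arXiv:2611.31718 (2026).

\bibitem{HZ} J.~Huang and L.~Zhang, \emph{A convergence framework for Airy$_\beta$ line ensemble via pole evolution}, arXiv:2411.10586 (2024).

\bibitem{IMS} T.~Imamura, M.~Mucciconi, and T.~Sasamoto, \emph{Solvable models in the KPZ class: approach through periodic and free boundary Schur measures}, arXiv:2204.08420 (2022).

\bibitem{Ka} S.~Karlin, \emph{Total positivity, Vol. I}, Stanford University Press, 1968.

\bibitem{KR} S.~Karlin and Y.~Rinott, \emph{Classes of orderings of measures and related correlation inequalities. I}, J. Multivariate Anal. \textbf{10} (1980), 467--498.

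\bibitem{KT} M.~Katori and H.~Tanemura, \emph{Non-equilibrium dynamics of Dyson's model with an infinite number of particles}, Comm. Math. Phys. \textbf{293} (2010), 469--497.

\bibitem{Le} B.~Ya.~Levin, \emph{Distribution of zeros of entire functions}, American Mathematical Society, 1980.

\bibitem{TW} C.~Tracy and H.~Widom, \emph{Nonintersecting Brownian excursions}, Ann. Appl. Probab. \textbf{17} (2007), 953--979.

\bibitem{Ts} L.-C.~Tsai, \emph{Infinite dimensional stochastic differential equations for Dyson's model}, Probab. Theory Relat. Fields \textbf{166} (2016), 801--850.

\bibitem{Wu} X.~Wu, \emph{Applications of optimal transport to Dyson Brownian motions and beyond}, preprint (2024).

\end{thebibliography}

\end{document}
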